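\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Mis}{\mathcal{M}}
\newcommand{\Bif}{\mathcal{B}}

\begin{document}

\title{Ergodic properties of exponential maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study absolutely continuous invariant measures for the maps $z\mapsto\lambda e^z$, allowing the orbit of the singular value to be dense. We prove that no map of this family preserves a probability measure equivalent to Lebesgue measure. We also prove that, for a residual set of parameters in the bifurcation locus, the map is conservative and ergodic for Lebesgue measure and has no absolutely continuous invariant measure at all, finite or $\sigma$-finite.
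\end{abstract}

\maketitle

\section{Introduction}

The statistical description of a chaotic map usually starts from an invariant measure which is absolutely continuous with respect to Lebesgue measure. Probability measures of this kind exist for a positive measure set of real quadratic maps \cite{Ja} and of rational maps \cite{Re2}. When there is none, one can often find an infinite, $\sigma$-finite one.

Crovisier, Guarino and Palmisano \cite{CGP} described a class of bimodal circle maps in which this alternative can be decided completely. The critical orbits of their maps follow irrational rotations. These prescribed orbits cut a neighbourhood of each critical point into pieces whose return times to a fixed interval can be estimated. An absolutely continuous invariant probability exists exactly when the return time is summable, and a $\sigma$-finite invariant measure always exists. In this paper we bring their approach to the exponential family
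$$f_\lambda(z)=\lambda e^z,\qquad \lambda\in\C^*,$$
where the critical points are replaced by the omitted value $0$.

Let us recall what is known. For $\lambda=1$, Rees \cite{Re1} and Lyubich \cite{Ly} proved that almost every orbit accumulates only on the orbit of $0$ and at infinity. In contrast, when $0$ is preperiodic the map is conservative and ergodic, and it has a $\sigma$-finite invariant measure equivalent to Lebesgue measure (see \cite{KU,Do1}). Whether this measure can be finite was a long-standing problem. It was answered in the negative by Dobbs and Skorulski \cite{DS}, for maps such that the orbit of $0$ is bounded and almost every orbit is dense, and by Kotus and \'Swi\c{a}tek \cite{KS}, for Misiurewicz maps.

These results rely on a disc which is never visited by the orbit of $0$. However, there are ergodic exponential maps for which this orbit is dense \cite{WZ}, and others for which it tends to infinity \cite{CW}. Two questions therefore remain:
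\begin{itemize}
\item Does \emph{some} exponential map preserve a probability measure equivalent to Lebesgue measure?
\item Does \emph{every} conservative and ergodic exponential map preserve a $\sigma$-finite measure equivalent to Lebesgue measure?
\end{itemize}
We show that the answer is no in both cases.

The second question is the transcendental form of a problem raised by Martens \cite{Ma}. He constructed $\sigma$-finite invariant measures for interval maps whose critical orbits lie in a closed invariant null set, and conjectured that they can fail to exist when a critical orbit is dense. His conjecture concerns real quadratic maps, which we do not discuss here. Smooth maps with no absolutely continuous $\sigma$-finite invariant measure are known among circle diffeomorphisms \cite{Ka}, critical circle homeomorphisms \cite{FG} and $C^1$ expanding maps \cite{CQ,AB}. To our knowledge, no rational or entire map was known to be conservative and ergodic for the area and to have no such measure.

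\subsection{Our setting}
We denote by $\Mis$ the set of parameters $\lambda\in\C^*$ for which the orbit of $0$ is finite; for instance $2\pi i\in\Mis$. We call them \emph{Misiurewicz parameters}. The closure $\Bif$ of $\Mis$ in $\C^*$ is the \emph{bifurcation locus}: it is the set where the functions $\lambda\mapsto f_\lambda^n(0)$ do not form a normal family. We only use the first description of $\Bif$.

\subsection{Basic definitions}
The Lebesgue measure of $A\subset\C$ is denoted by $|A|$. Absolute continuity always refers to this measure.

\begin{definition}
The map $f_\lambda$ is \emph{conservative} if almost every point of each Borel set returns to that set. It is \emph{conservative and ergodic} if, whenever $|A|>0$, almost every point of $\C$ visits $A$ infinitely often.
\end{definition}

\begin{definition}
An invariant measure $\mu$ is \emph{invertible} if $f_\lambda$ is injective on a Borel set of full $\mu$-measure.
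\end{definition}

\subsection{Statements of the main results}
Our first result holds for all parameters.

\begin{maintheorem}\label{thmA}
For every $\lambda\in\C^*$, every absolutely continuous invariant probability measure of $f_\lambda$ is invertible.

In particular, $f_\lambda$ preserves no probability measure equivalent to Lebesgue measure. If $f_\lambda$ is conservative, it has no absolutely continuous invariant probability measure.
\end{maintheorem}

\begin{remark}
Invertible measures cannot be excluded, since a Siegel disc carries absolutely continuous invariant probabilities. We do not know whether the Julia set can carry one.
\end{remark}

Our second result shows that, typically, allowing infinite measures does not help.

\begin{maintheorem}\label{thmB}
There is a dense $G_\delta$ subset of $\Bif$ such that, for each $\lambda$ in this subset, $f_\lambda$ is conservative and ergodic and has no non-zero absolutely continuous $\sigma$-finite invariant measure.
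\end{maintheorem}

The proof of Theorem~\ref{thmA} follows the scheme of \cite{CGP}: a finite invariant measure forces the return time of an induced map to be summable, and the return time is bounded from below by following the singular orbit. Here both steps have to be carried out with no information on that orbit. The first one uses unstable discs as in Ledrappier \cite{Le} and Przytycki's shrinking neighbourhoods \cite{Pr}, without assuming that $\log|Df|$ is integrable. The second one develops the mechanism of \cite{Re1,Ly}, in which one large excursion produces another.

For Theorem~\ref{thmB} we prescribe the singular orbit, by a nested choice of parameters in the tradition of \cite{HK}. As in \cite{CGP}, the prescribed orbit cuts a neighbourhood of the singular value into pieces with known itineraries. We group the far left half-plane into \emph{levels}. We arrange that the mass entering one level is spread over a fixed disc with controlled density, and is then sent to a lower level. Repeating this many times forces any invariant density to vary by a huge factor between two sets of definite area. Baire category arguments for the non-existence of $\sigma$-finite measures were used in \cite{CQ,AB}, where arbitrary $C^1$ perturbations are available.

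\subsection{Organization of the paper}
Section~\ref{prelim} collects general facts. In Section~\ref{induced} we study the return time of the induced maps. Section~\ref{levels} describes how the orbits of a Misiurewicz map reach the levels. The singular orbit is constructed in Section~\ref{construction}, and the Markov properties of the transitions between levels are proved in Section~\ref{markov}. The main theorems are deduced in Section~\ref{proofs}. Generic ergodicity is proved in Appendix~\ref{appendix}.

\section{Preliminaries}\label{prelim}

\subsection{Notations and definitions}
We write $f=f_\lambda$ when the parameter is fixed.
\begin{itemize}
\item $D(a,\rho)$ is an open disc and $\DD=D(0,1)$. If $D$ is a disc, $tD$ is the concentric disc whose radius is $t$ times larger.
\item $E^k$ is the $k$-th iterate of the real exponential function.
\item The singular orbit is $v_t=v_t(\lambda)=f_\lambda^t(0)$, $t\ge0$. The map $f^t$ is a covering over $\C\setminus\{v_0,\dots,v_{t-1}\}$.
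\item The orbit of $z$ is written $z_n=f^n(z)$. Thus $Df^n(z)=z_1z_2\cdots z_n$.
\item A \emph{branch of order $n$} is a holomorphic right inverse of $f^n$, defined on a simply connected domain. It is univalent. The branch \emph{along} $z_0,\dots,z_n$ is the one sending $z_n$ to $z_0$.
\end{itemize}
We use freely Koebe's distortion and one-quarter theorems, and Vitali's covering lemma. We also use the \emph{blow-up property} (see \cite{Be}): if an open set $U$ meets the Julia set and $K\subset\C^*$ is compact, then $f^n(U)\supset K$ for all large $n$.

\subsection{Two general estimates}

\begin{lemma}\label{branch}
Let $\varphi$ be a branch of order $n\ge1$ on $D(a,\rho)$. Then $|\varphi'(a)|\le4\pi/\rho$, and $|\varphi(z)-\varphi(a)|\le60|z-a|/\rho$ for $|z-a|\le\rho/2$.
\end{lemma}

\begin{proof}
The map $f$ is injective on the image of $\varphi$, so this image contains no disc of radius larger than $\pi$. Apply Koebe's theorems.
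\end{proof}

The next lemma is the easy half of Kac's formula.

\begin{lemma}\label{kac}
Let $\mu$ be an invariant measure, possibly infinite, and let $A,H$ be Borel sets. Let $\mathcal N(z)$ be the number of integers $i\ge1$ such that $z_i\in A$ and $z_1,\dots,z_i\notin H$. Then $\int_H\mathcal N\,d\mu\le\mu(A)$.
\end{lemma}

\begin{proof}
Let $H_i$ be the set of $z\in H$ for which $i$ is counted. The sets $f^{-(n-i)}(H_i)$, $1\le i\le n$, are disjoint subsets of $f^{-n}(A)$. Hence $\sum_{i\le n}\mu(H_i)\le\mu(A)$.
\end{proof}

\subsection{Misiurewicz parameters}
If $\lambda_0\in\Mis$, then some $v_n(\lambda_0)$ is a repelling periodic point $p$ and the Julia set is $\C$ (see \cite{EL}). Let $p(\lambda)$ be the continuation of $p$. We say that $\lambda_0$ is \emph{transversal} if, for some such $n$, the function $v_n(\lambda)-p(\lambda)$ has a simple zero at $\lambda_0$. The following weak form of transversality is enough for us.

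\begin{lemma}\label{transversal}
Transversal parameters are dense in $\Mis$.
\end{lemma}

\begin{proof}
Let $q$ be the period of $p$, let $\kappa(\lambda)$ be its multiplier and let $\chi_\lambda$ be a linearizing coordinate at $p(\lambda)$, with values in a disc. Choose $y\ne p$ in the domain of $\chi_{\lambda_0}$ with $f_{\lambda_0}^m(y)=p$, and continue it as a preimage $y(\lambda)$ of $p(\lambda)$. The function $a(\lambda)=\chi_\lambda(v_n(\lambda))$ vanishes at $\lambda_0$ with a finite order $d$. Otherwise $v_{n+q}\equiv v_n$ on $\C^*$, which fails at $\lambda=1$.

Put $\lambda=\lambda_0+\varepsilon_ks$, where $\varepsilon_k^d=\kappa(\lambda_0)^{-k}$. As $k\to\infty$, the function $a(\lambda)\kappa(\lambda)^k-\chi_\lambda(y(\lambda))$ converges, locally uniformly in $s$, to $cs^d-\chi_{\lambda_0}(y)$ with $c\neq0$. The zeros of this limit are simple. By Hurwitz's theorem $v_{n+kq}(\lambda)-y(\lambda)$ has a simple zero close to $\lambda_0$, and so does $v_{n+kq+m}(\lambda)-p(\lambda)$.
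\end{proof}

\section{Induced maps}\label{induced}

In this section $\lambda$ is arbitrary. Let $D$ be a disc. An integer $n\ge1$ is a \emph{good time} for $z\in D$ if $z_n\in D$ and the branch along $z_0,\dots,z_n$ is defined on $2D$. We denote by $\tau_k(z)\le\infty$ the first good time larger than $k$. The induced map on $D$ is $f^{\tau_0}$. We prove two propositions.

\begin{proposition}\label{tail}
If $D$ meets the Julia set, there are $k\ge0$ and $c>0$ such that, for all large $N$,
$$|\{z\in D:\tau_k(z)>N\}|\ge c\,(\log N)^{-4}.$$
\end{proposition}

\begin{proposition}\label{summable}
If $f$ has an absolutely continuous invariant probability measure which is not invertible, then there is a disc $D$ meeting the Julia set on which every $\tau_k$ is Lebesgue integrable.
\end{proposition}

\subsection{The return time is not summable}
For an orbit $(z_n)$ we put
$$S_n=\log|Df^n(z_0)|,\qquad m_n=S_n-\max_{0\le i<n}S_i .$$
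We call $m_n$ the \emph{margin} at time $n$. At good times the margin is bounded. We show in three steps that many orbits keep it far from zero for a long time.

\subsubsection{Step 1. Producing a large margin}

\begin{lemma}\label{climb}
Given $R_0\ge1$, there is a compact rectangle $Q\subset\{\re z\ge R_0\}$ with the following property. For every large $R$ there are $k\le R$ and a disc of radius $R^{-2}/8$ in $Q$, all of whose points satisfy $\re z_l\ge R_0$ for $l\le k$ and $\re z_k\ge R$.
\end{lemma}

\begin{proof}
Put $w_0=R+1$ and $w_{l+1}=\Log w_l-\Log\lambda$, with principal logarithms, so that $|\im w_l|\le2\pi$. Fix a large $R_1\ge R_0+2$ such that $\re w_l\ge R_1$ implies $\re w_{l+1}\ge R_0+1$ and $|w_{l+1}|\le|w_l|^{1/2}$. Let $k$ be the first index with $\re w_k<R_1$. Then $k\le R$ and $|w_0\cdots w_{k-1}|\le(R+1)^2$.

The logarithm is $1$-Lipschitz on $\{\re w\ge1\}$, so the successive pull-backs of $D(w_0,1)$ lie in the discs $D(w_l,1)$. The last one contains a disc of radius $(R+1)^{-2}/4$ and lies in $Q=[R_0,R_1+1]\times[-8,8]$.
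\end{proof}

\subsubsection{Step 2. How a large margin can be lost}
Let $N$ be large and put $b=5\log N$. We introduce a union of $N$ vertical strips,
$$Y=\bigcup_{0\le t<N}\big\{z:\ \big|\re z+\log|\lambda\, Df^t(0)|\,\big|\le b+1\big\}.$$

\begin{lemma}\label{shadow}
Let $0\le i<n\le N$. If $S_l-S_i\le-b$ for $i<l<n$, and $|S_n-S_i|\le b$, then $z_i\in Y$.
\end{lemma}

\begin{proof}
For $l>i$ put $d_l=v_{l-i-1}-z_l$. Then $|d_{i+1}|=e^{S_{i+1}-S_i}$ and $d_{l+1}=z_{l+1}(e^{d_l}-1)$. By induction,
$$|d_l|\le(1+2e^{-b})^{l-i}e^{S_l-S_i}\le2e^{-b}\qquad(i<l<n).$$
Since $\log|v_{l-i}|-\log|z_{l+1}|=\re d_l$, the numbers $S_n-S_{i+1}$ and $\log|Df^{n-i-1}(0)|$ differ by at most $2Ne^{-b}\le1$. Finally $S_{i+1}-S_i=\re z_i+\log|\lambda|$.
\end{proof}

\subsubsection{Step 3. A large margin is rarely lost}

\begin{lemma}\label{rare}
Let $Z$ be the set of $z\in Q$ for which there is $1\le i\le N$ with $m_i\ge b$ and $z_i\in Y$. Then $|Z|\le CN^{-2}\log N$, where $C$ depends only on $Q$.
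\end{lemma}

\begin{proof}
Suppose that $m_i\ge b$ and put $\rho=e^b/(4N)$. Given $|d_i|<\rho$, define $d_{l-1}=\Log(1+d_l/z_l)$ for $l=i,\dots,1$. By descending induction,
$$|d_l|\le(1+2\rho e^{-b})^{i-l}\rho\, e^{S_l-S_i}\le2\rho\, e^{S_l-S_i}.$$
Indeed, this bound gives $|d_l/z_l|\le2\rho e^{S_{l-1}-S_i}\le2\rho e^{-b}=1/(2N)$. Hence the branch $z_i+d_i\mapsto z_0+d_0$ is defined on $D(z_i,\rho)$ and takes its values in $D(z_0,1)$.

The strips $Y$ occupy a proportion at most $CNb/\rho$ of $D(z_i,\rho/2)$. By Koebe's theorems, $z_0$ is the centre of a disc of radius at most $1$ in which $f^{-i}(Y)$ occupies a proportion at most $CNb/\rho$. By Vitali's lemma, the points of $Z$ corresponding to a given $i$ have area at most $CNb/\rho$. Summing over $i$ gives $|Z|\le CN^3be^{-b}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tail}]
Choose $R_0\geq 1$ such that $D\subset\{\re z<R_0\}$, and apply Lemma~\ref{climb} with $R=b+|\log|\lambda||$. Let $G$ be the resulting disc with $Z$ removed. By Lemma~\ref{rare}, $|G|\ge c(\log N)^{-4}$.

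Let $z\in G$, and let $k$ be the time given by Lemma~\ref{climb}. We have $S_0\le\dots\le S_k$, so $m_{k+1}=\log|z_{k+1}|\ge b$. We claim that
\begin{equation}\label{margins}
|m_n|\ge b\qquad\text{for } k<n\le N.
\end{equation}
Otherwise let $n$ be the first exception, and let $i<n$ be the last time with $m_i\ge b$. For $i<l<n$ we have $m_l\le-b$, so the running maximum remains equal to $S_i$. Lemma~\ref{shadow} gives $z_i\in Y$, contradicting $z\notin Z$.

Suppose now that $1\le n\le N$, that $z_n\in D$, and that the branch along $z_0,\dots,z_n$ is defined on $2D$. Then $n>k$. By Lemma~\ref{branch}, $S_n-S_i\ge-C$ for all $i<n$, while $S_n-S_{n-1}=\log|z_n|\le C$. Here $C$ depends only on $D$. Thus $|m_n|\le C$, which contradicts \eqref{margins} for large $N$.

By the blow-up property, $f^{k_0}(D)\supset Q$ for some $k_0$ independent of $N$. We have shown that $\tau_{k_0}>N$ on $D\cap f^{-k_0}(G)$. This set has area at least $|G|/\sup_D|Df^{k_0}|^2$.
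\end{proof}

\subsection{A finite measure makes the return time summable}
Let $\mu$ be as in Proposition~\ref{summable} and let $h$ be its density. Invariance means that $h(w)=|w|^{-2}\sum_{f(z)=w}h(z)$ almost everywhere. Hence the Jacobian
$$J(z)=|f(z)|^2\,h(f(z))/h(z)$$
is at least $1$ at $\mu$-almost every $z$, with equality only if $z$ is the unique preimage of $f(z)$ at which $h>0$. As $\mu$ is not invertible, $\mu\{J>1\}>0$. Restricting $\mu$ to an invariant set and normalizing, we may assume that the Birkhoff averages of $\min(\log J,1)$ have limit larger than some $4a>0$ almost everywhere.

Let $\hat\mu$ be the natural extension of $\mu$ to the space of two-sided orbits $(z_n)_{n\in\mathbb Z}$. We have
\begin{equation}\label{cocycle}
2\log|Df^n(z_{-n})|=\sum_{l=1}^n\log J(z_{-l})+\log h(z_{-n})-\log h(z_0).
\end{equation}
In particular $|Df^n(z_{-n})|\to\infty$ in measure. Consider the sets
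$$K_C=\Big\{z:\ |z|\le C,\ \ \tfrac1C\le h(z)\le C,\ \ |z-v_t|\ge\tfrac1{C(t+1)}\text{ for all }t\ge0\Big\}.$$
The discs removed around the singular orbit have total area $O(C^{-2})$. Since $\mu$ is absolutely continuous, $\mu(K_C)\to1$ as $C\to\infty$.

By \eqref{cocycle}, read along forward orbits, $\mu$-almost every $z$ returns infinitely often to some $K_C$ with $|Df^n(z)|\to\infty$ along these returns. So $\mu$ is carried by the Julia set.

\begin{lemma}\label{unstable}
For $\hat\mu$-almost every orbit there is $r>0$ such that, for every $n$, the branch along $z_{-n},\dots,z_0$ is defined on $D(z_0,r)$.
\end{lemma}

\begin{proof}
For almost every orbit there is $C$ such that the times $n_1<n_2<\cdots$ with $z_{-n_i}\in K_C$ have a positive asymptotic density. For large $i$ we then have $n_{i+1}\le2n_i$ and, by \eqref{cocycle}, $|Df^{n_i}(z_{-n_i})|\ge e^{an_i}$.

Fix a large $i_0$, and a radius $r_{i_0}\le1$ such that the branch of order $n_{i_0}$ is defined on $D(z_0,r_{i_0})$. Put $r_{i+1}=(1-i^{-2})r_i$. Assume that the branch of order $n_i$ is defined on $D(z_0,r_i)$. By Koebe's theorem it maps $D(z_0,r_{i+1})$ into the disc with centre $z_{-n_i}$ and radius
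$$i^4e^{-an_i}<\frac1{C(n_i+1)}.$$
This disc avoids $v_0,\dots,v_{n_i}$, so all branches of order at most $n_i$ are defined on it. Hence the branch of order $n_{i+1}$ is defined on $D(z_0,r_{i+1})$. Take $r=\lim r_i>0$.
\end{proof}

For a disc $D$, let $\Omega_n$ be the set of two-sided orbits such that $z_0\in D$ and the branch along $z_{-n},\dots,z_0$ is defined on $2D$. These sets decrease to a set $\Omega$. By Lemma~\ref{unstable} we can fix $D$ so that $\alpha=\hat\mu(\Omega)>0$. This disc meets the Julia set.

\begin{lemma}\label{lower}
The image of $\hat\mu|_\Omega$ under $(z_n)\mapsto z_0$ has a density which is bounded below on $D$ by a positive constant.
\end{lemma}

\begin{proof}
The image of $\hat\mu|_{\Omega_n}$ has density $h_n=\sum_\varphi(h\circ\varphi)|\varphi'|^2$ on $D$, where $\varphi$ runs over the branches of order $n$ on $2D$. The functions $h_n$ decrease to the density in the statement.

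Let $0<\varepsilon<\alpha/8$, and let $u\ge0$ be continuous with compact support and $\|u-h\|_{L^1}<\varepsilon$. Given $\eta>0$, let $\Gamma_n$ be the set of those $\varphi$ for which $\varphi(D)$ has diameter less than $\eta$. The sets $\varphi(D)$ are disjoint. Since $|Df^n(z_{-n})|\to\infty$ in measure, $\sum_{\Gamma_n}\mu(\varphi(D))\ge\alpha/2$ for large $n$. If $\eta$ is small, uniform continuity of $u$ gives
$$\sum_{\varphi\in\Gamma_n}|\varphi(D)|\inf_{\varphi(D)}u\ \ge\ \alpha/2-2\varepsilon\ \ge\ \alpha/4 .$$
By Koebe's theorem, $\sum_{\Gamma_n}(u\circ\varphi)|\varphi'|^2\ge c$ everywhere on $D$, where $c>0$ depends only on $\alpha$ and $D$. Replacing $u$ by $h$ changes this sum by less than $\varepsilon$ in $L^1(D)$. Hence $\int_D(c-h_n)^+\le\varepsilon$ for all large $n$. Let $n\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{summable}]
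Each return time to $\Omega$ of an orbit in $\Omega$ is a good time for $z_0$. So $\tau_k(z_0)$ is at most the $(k+1)$-st return time, and Kac's formula gives $\int_\Omega\tau_k(z_0)\,d\hat\mu\le k+1$. We conclude with Lemma~\ref{lower}.
\end{proof}

\section{Large excursions of Misiurewicz maps}\label{levels}

In Sections~\ref{levels} to~\ref{markov} we fix a transversal parameter $\lambda_0\in\Mis$. We write $g=f_{\lambda_0}$ and denote by $P$ the finite orbit of $0$ under $g$. Constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, may depend on $\lambda_0$. The constants called \emph{absolute} do not; this will be essential in Section~\ref{proofs}.

\subsection{First entry to a right half-plane}
Entry times of this kind were studied in detail by Dobbs \cite{Do2}. We only need a very rough bound.

\begin{lemma}\label{entry}
The area of the set of $z\in D(3,1)$ such that $\re g^n(z)\le R$ for all $n\le E^2(2R)$ tends to $0$ as $R\to\infty$.
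\end{lemma}

\begin{proof}
The singular orbit lands on a repelling cycle. Hence, for small $r>0$ and all $t$, the branch $\varphi_t$ of order $t$ sending $v_t$ to $0$ is defined on $D(v_t,2r)$, and $|\varphi_t|\le Cre^{-ct}$ there.

\emph{Step 1. If $\re z\le R$ and $|z|\le|\lambda_0|e^R$, then $\Delta=D(z,r/200)$ meets $\{\re z>R+2\}$ after at most $Ce^R$ iterates.}

Fix $A>4$ so large that $\re w\ge A$ implies
$$g(D(w,r/200))\supset D(g(w),4),\quad g(D(w,4))\supset D(|g(w)|,4),\quad |g(w)|\ge\re w+1.$$
A disc of radius $4$ centred in $\{\re w\ge A\}$ thus reaches $\{\re z>R+2\}$ within $R+2$ iterates.

Suppose that $\re z<A$. The set $g(\Delta)$ contains $D(g(z),c|g(z)|)$. If $|g(z)|$ is small, we follow this disc along the singular orbit, using Koebe's theorem for the branches $\varphi_t$, until it has a definite size. In all cases, an iterate of $\Delta$ of order at most $C(1+|\re z|)$ contains a disc of definite radius centred in a fixed compact set. By the blow-up property and compactness, a bounded number of further iterates covers $D(A,4)$. If $\re z\ge A$, then $g(\Delta)\supset D(g(z),4)$, and one of the two previous arguments applies to this disc.

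\emph{Step 2. Free times are frequent.}

Consider an orbit of $g$ which starts in $D(3,1)$ and stays in $\{\re z\le R\}$ up to time $n$. We call $n\ge1$ \emph{free} if the branch along $z_0,\dots,z_n$ is defined on $D(z_n,r)$. If $n$ is not free, then some pull-back of $D(z_n,r)$ along the orbit, of order $t<n$, contains $0$. The corresponding branch is a restriction of $\varphi_t$, so $|z_{n-t}|\le Cre^{-ct}$ and
$$\re z_{n-t-1}\le\log(Cr)-ct .$$
Since $|z_{n-t-1}|\le|\lambda_0|e^R$, we get $t\le Ce^R$. If $r$ is small, the same inequality shows that $z_{n-t-1}$ is far from $P$, so $n-t-1$ is free or zero. Hence any $Ce^R$ consecutive times contain a free one.

\emph{Step 3. Counting.}

Let $F_n$ be the set of $z\in D(3,1)$ which stay in $\{\re z\le R\}$ up to time $n$ and for which $n$ is free. Let $\ell(u)$ be the first entry time of $u$ to $\{\re z>R+1\}$. For $z\in F_n$, let $U$ be the pull-back of $D(z_n,r/100)$ along the orbit. By Lemma~\ref{branch}, $U\subset D(3,2)$ and $\ell>n$ on $U$.

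The map $g$ is $|\lambda_0|e^{R+3}$-Lipschitz on $\{\re z\le R+3\}$. So by Step~1, the inequality $\ell\le n+Ce^R$ holds on a proportion at least $\exp(-CRe^R)$ of $U$. Vitali's lemma gives
$$|F_n|\le\exp(CRe^R)\,\big|\{u\in D(3,2):n<\ell(u)\le n+Ce^R\}\big| .$$
Hence $\sum_n|F_n|\le\exp(CRe^R)$, with a larger $C$. By Step~2, each point in the statement belongs to at least $ce^{-R}\exp(e^{2R})$ of the sets $F_n$. The lemma follows.
\end{proof}

\subsection{Levels}
For a large integer $j$ and $\varepsilon\ge0$, let
$$H_j^\pm(\varepsilon)=\Big\{z:\ e^j-\varepsilon\le\log|z|\le2e^j+\varepsilon,\ \ \big|\arg z\mp\tfrac{3\pi}4\big|\le\tfrac1{10}+\varepsilon\Big\}.$$
We put $H_j^\pm=H_j^\pm(0)$ and $\hat H_j^\pm=H_j^\pm(1/10)$. The sets $\hat H_j^\pm$ are pairwise disjoint, $\pm\im z>0$ on $\hat H^\pm_j$, and
\begin{equation}\label{range}
\tfrac13\exp(e^j)\le-\re z\le2\exp(2e^j)\qquad\text{on }\hat H_j^\pm .
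\end{equation}
Given an integer $N$, let $W_j^\pm$ be the set of $x\in D(3,2)$ for which there is $n=n(x)\le N$ such that
$$g^n(x)\in H_j^\pm,\qquad |g^l(x)|\le4e^j\ \text{ and }\ \re g^l(x)\ge-N\quad\text{for }l<n .$$
The next proposition says that a definite area is shared among a number of levels which is much larger than the time needed to reach them.

\begin{proposition}\label{share}
There is an absolute constant $c_0>0$ with the following property. For arbitrarily large $N$, putting $M=N^2$, there are integers $j_0<j_1$ and numbers $a_j\ge0$, indexed by $j_0+M^2\le j\le j_1$, such that
\begin{equation}\label{sizes}
M^3\le j_0,\qquad j_1^3\le\exp(e^{j_0}),
\end{equation}
\begin{equation}\label{masses}
\sum_ja_j\ge c_0,\qquad |W_i^\pm|\ge a_j\quad\text{whenever } j-M^2\le i\le j .
\end{equation}
\end{proposition}

\begin{proof}
Let $R$ be large and put
$$N=\lfloor E^2(2R)\rfloor+5,\qquad j_0=\lfloor E^3(R/2)\rfloor,\qquad j_1=\lfloor E^4(2R)\rfloor.$$
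Then \eqref{sizes} holds. A \emph{piece with centre $\zeta$} is the image of $D(\zeta,10)$ by a branch of positive order, where $\re\zeta>R$. Such a branch extends to $D(\zeta,R/2)$, which avoids $P$. So its distortion on $D(\zeta,10)$ is less than $2$, and by Lemma~\ref{branch} all the intermediate pull-backs have diameter less than $1$.

Apply Lemma~\ref{entry} and Vitali's lemma at the first entry to $\{\re z>R\}$. We obtain finitely many disjoint pieces in $D(3,2)$, of order at most $N-5$, whose total area is larger than an absolute constant. Up to that order their iterates have modulus at most $|\lambda_0|e^R+10\le N$, and their centres satisfy $R<\re\zeta\le|\lambda_0|e^R$.

Consider a piece with centre $\zeta$ and put $\rho=|g(\zeta)|$. The square of side $2\pi$ centred at $\zeta$ is mapped by $g$, with absolutely bounded distortion, over the rectangle
$$T(\rho)=[\rho,4\rho]\times[0,\rho].$$
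Pack $T(\rho)$ with disjoint discs of radius $10$ and pull them back. This gives new pieces, which occupy an absolute proportion of the old one. We perform this refinement twice. For each of the final pieces $U$, the number $\rho_U=|g(\zeta)|$ satisfies
$$2E^3(R/2)\le\rho_U\le E^4(2R)/8 .$$

Let $i$ be an integer in $[\frac32\rho_U,3\rho_U]$. The rectangle $T(\rho_U)$ contains $\lfloor\rho_U/2\pi\rfloor$ squares of side $2\pi$ with disjoint interiors, centred on the line $\re z=i-\log|\lambda_0|$. Each of them is mapped by $g$, with absolutely bounded distortion, over the square
$$\{z:\ e^i\le\re z+\log|\lambda_0|\le2e^i,\ \ 0\le\im z\le e^i\}.$$
An absolute proportion of this last square is mapped into $H_i^+$, and the same holds for $H_i^-$. The orbits so described satisfy the conditions defining $W_i^\pm$. Therefore
$$|W_i^\pm\cap U|\ge c'\,|U|/\rho_U$$
with $c'$ absolute. Let $a_j$ be the sum of $c'|U|/\rho_U$ over the pieces with $2\rho_U\le j\le3\rho_U$. As $M^2\le\rho_U/2$, we obtain \eqref{masses}.
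\end{proof}

From now on $N$ is given by Proposition~\ref{share} and is as large as needed. All levels $j$ lie in $[j_0,j_1]$, and $o(1)$ refers to $N\to\infty$, uniformly in $j$.

\subsection{Persistence under perturbation}
Let $\mathcal V=D(\lambda_0,e^{-j_1^2})$.

\begin{lemma}\label{persist}
Let $x\in W_j^\pm$, $n=n(x)$ and $\zeta=g^{n-1}(x)$. For $\lambda\in\mathcal V$ there is a branch $\theta_\lambda$ of $f_\lambda$ of order $n-1$ on $D(\zeta,1)$, holomorphic in $\lambda$, such that:
\begin{enumerate}
\item $|f_\lambda^{n-1}(x)-f_{\lambda'}^{n-1}(x)|\le e^{j^2/2}|\lambda-\lambda'|$ for $\lambda,\lambda'\in\mathcal V$, and $\theta_\lambda(f_\lambda^{n-1}(x))=x$;
\item $e^{-j^2/2}\le|\theta_\lambda'|\le1$;
\item for $l<n-1$, the set $f_\lambda^l(\theta_\lambda(D(\zeta,1)))$ lies within $o(1)$ of $g^l(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The branch $\theta$ of $g$ along $x,\dots,\zeta$ is defined on $D(\zeta,e^j/2)$. By Lemma~\ref{branch}, all pull-backs of $D(\zeta,2)$ along this orbit have diameter $O(e^{-j})$. Near them $|Dg|\le5e^j$. Since $n\le N\le j^{1/6}$, induction on $l$ gives
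$$|f_\lambda^l-f_{\lambda'}^l|\le(Ce^j)^{l}\,|\lambda-\lambda'|\le e^{j^2/2}|\lambda-\lambda'|\quad\text{on }\theta(D(\zeta,2)),\qquad l\le n-1 .$$
Thus $f_\lambda^{n-1}\circ\theta$ is within $e^{-j^2/2}$ of the identity on $D(\zeta,2)$. It has a holomorphic inverse on $D(\zeta,3/2)$, and we let $\theta_\lambda$ be $\theta$ composed with this inverse. The lower bound in (2) follows from the bound on the derivative along the orbit. The upper bound follows from (3) and Cauchy's estimate.
\end{proof}

Put $\delta_j=\exp(-e^j/2)$, and let $\hat W_j$ be the $2\delta_j^{1/2}$-neighbourhood of $W_j^+$.

\begin{remark}\label{disjoint}
Let $u\in\theta_\lambda(D(\zeta,1/50))$. Then $n$ is the first time at which $\re f_\lambda^n(u)<-2N$, and $f_\lambda^n(u)\in\hat H_j^\pm$. So $u$ determines $n$, $j$ and the sign. By Lemma~\ref{persist}(2) this applies to all $u\in D(x,e^{-j^2})$. In particular the sets $\hat W_j$ are pairwise disjoint subsets of $D(3,3)$.
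\end{remark}

\section{Construction of the singular orbit}\label{construction}

In this section we construct an open set of parameters close to $\lambda_0$. For these parameters the singular orbit passes, again and again, near all the points of a fine net in each $W_j^+$. We fix a maximal $\delta_j$-separated subset $X_j$ of $W_j^+$. Then
\begin{equation}\label{net}
|W_j^+|\le\pi\delta_j^2\,\#X_j,\qquad \#X_j\le100\exp(e^j).
\end{equation}

\subsection{Checkpoints}
Let $n_0$ be such that $v_{n_0}(\lambda)-p(\lambda)$ has a simple zero at $\lambda_0$. We fix a small $r>0$, independent of $N$, and use the coordinate $\pi_\lambda(y)=p(\lambda)+ry$.

\begin{definition}
A \emph{checkpoint} consists of an integer $n$ and holomorphic maps $\Lambda:\DD\to\C^*$ and $\varphi:\DD^2\to\C$ such that
$$f_{\Lambda(w)}^n(\varphi(w,y))=\pi_{\Lambda(w)}(y),\qquad\varphi(w,w)=0 .$$
Its \emph{depth} is the harmonic function $s(w)=-\log|\partial_y\varphi(w,0)|$.

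A \emph{step} from this checkpoint consists of an integer $m$ and a holomorphic map $\psi:\DD^2\to D(0,1/100)$ such that $f_\lambda^m(\pi_\lambda(\psi(w,y)))=\pi_\lambda(y)$ for $\lambda=\Lambda(w)$.
\end{definition}

In other words, $w$ is the position of the singular orbit at time $n$, and $\varphi(w,\cdot)$ is the univalent pull-back along this orbit. The map $\Lambda$ is injective, and $\Lambda(0)\in\Mis$. If $r$ is small, transversality and the inverse function theorem give a first checkpoint $(n_0,\Lambda_0,\varphi_0)$. It has $\Lambda_0(0)=\lambda_0$ and positive depth, and its maps extend to a neighbourhood of the closed discs.

A step $(m,\psi_k)$ from a checkpoint $(n_k,\Lambda_k,\varphi_k)$ produces a new one. For $w'\in\DD$, the map $w\mapsto\psi_k(w,w')$ has a unique fixed point $\omega_k(w')\in D(0,1/100)$, which is holomorphic in $w'$. We put $n_{k+1}=n_k+m$ and
$$\Lambda_{k+1}=\Lambda_k\circ\omega_k,\qquad \varphi_{k+1}(w',y)=\varphi_k\big(\omega_k(w'),\psi_k(\omega_k(w'),y)\big).$$

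For $\lambda=\Lambda_k(w)$ and $l\le k$, let $w_l=\omega_l\circ\dots\circ\omega_{k-1}(w)$, so that $\lambda=\Lambda_l(w_l)$. We abbreviate $s_l=s_l(w_l)$. The following properties are immediate.
\begin{enumerate}
\item[(S1)] As $w$ ranges over $\DD$, the point $w_l$, for $l<k$, stays in a subset of $D(0,1/100)$ of diameter at most $10^{-(k-l)}$, by Cauchy's estimate. In particular $\Lambda_k(\DD)$ has diameter at most $C10^{-k}$.
\item[(S2)] By Koebe's theorem, $s_{l+1}-s_l$ differs from $-\log|\partial_y\psi_l(w_l,0)|$ by at most $1$. Hence $s_{l+1}-s_l\ge1$, and all depths are positive.
\item[(S3)] By Harnack's inequality, $s_l(w)$ lies between $s_l(0)/2$ and $2s_l(0)$ for $|w|\le1/4$.
\end{enumerate}

\subsection{Elementary branches}
We use three families of branches which do not depend on $N$.
\begin{itemize}
\item Let $q$ be a multiple of the period of $p$ with $|Dg^q(p)|>200$. The local branch of order $q$ fixing $p(\lambda)$ defines the \emph{idle step}. It increases the depth by $O(1)$ and leaves $\Lambda(0)$ unchanged.
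\item By the blow-up property, some iterate $g^{n_*}$ maps $D(p,r/200)$ over the closure of $D(3,2)$. Hence there is $\rho_*>0$ such that, for $x\in D(3,2)$ and $\lambda$ near $\lambda_0$, there is a branch $\pi_\lambda\circ\beta_{x,\lambda}$ of order $n_*$ on $D(x,\rho_*)$. Here $\beta_{x,\lambda}$ takes its values in $D(0,1/100)$ and $|\beta_{x,\lambda}'|\asymp1$.
\item The preimages of $p$ are dense. Pulling back along the cycle and then to one of them, we find for $\lambda$ near $\lambda_0$ a map $\eta_\lambda:\DD\to D(1/3,1/20)$ such that $\pi_\lambda\circ\eta_\lambda\circ\pi_\lambda^{-1}$ is a branch of fixed order and $|\eta_\lambda'(0)|\asymp1$.
\end{itemize}
These branches are holomorphic in $\lambda$, and the orbits they describe stay in a fixed bounded set.

\subsection{The stages}\label{stages}
We go through one stage for each $j=j_0,\dots,j_1$. Stage $j$ has two phases.
\begin{description}
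\item[Waiting phase] Make idle steps until $s_k(0)\ge\exp(e^j)/100$.
\item[Active phase] Make steps until $s_k(0)\ge100\exp(2e^j)$. If $j-M\ge j_0$ and $X_{j-M}\ne\emptyset$, use the \emph{visiting steps} defined below, running through the points of $X_{j-M}$ in cyclic order. Otherwise use idle steps.
\end{description}
We shall see that a visiting step to a point of $X_{j-M}$ increases the depth by at most $3e^{j-M}$. Together with (S2) and (S3), this has the following consequences for every parameter $\Lambda_k(w)$ with $|w|\le1/100$, where $k$ is at or after the end of the phase considered.
\begin{enumerate}
\item[(S4)] The active phase of stage $j$ starts at depth less than $\exp(e^j)/10$, and ends at a depth between $10\exp(2e^j)$ and $300\exp(2e^j)$.
\item[(S5)] The waiting phase of stage $j$ has at least $c\exp(e^j)$ steps. Indeed, it raises the depth from at most $300\exp(2e^{j-1})$ to at least $\exp(e^j)/200$.
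\end{enumerate}
During the first waiting phase $\Lambda_k(0)=\lambda_0$. By (S1), (S5) and \eqref{sizes}, we have $\Lambda_k(\DD)\subset\mathcal V$ from the end of this phase on.

\subsection{Visiting steps}\label{visit}
Let $k$ be a checkpoint in the active phase of stage $j+M$, and let $x\in X_j$. We take $n$, $\zeta$ and $\theta_\lambda$ from Lemma~\ref{persist}. In the visiting step to $x$, the singular orbit goes near $x$ and follows it to level $j$. It then falls close to $0$, repeats an initial part of its own history, and comes back near $p$. We construct the step backwards.

Put $\lambda'=\Lambda_k(0)$ and $z_*=f_{\lambda'}^n(x)\in\hat H_j^+$. By \eqref{range} and (S4), there is a checkpoint $l$ in the active phase of stage $j$ such that $|s_l+\re z_*|\le3e^j$ for the parameter $\lambda'$. By (S5), applied to stage $j+1$,
\begin{equation}\label{far}
k-l\ge\exp(e^j).
\end{equation}
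For $(w,y)\in\DD^2$ and $\lambda=\Lambda_k(w)$, the number $\varphi_l(w_l,\eta_\lambda(y))$ is not zero, since $\eta_\lambda(y)\ne w_l$. So we can define a holomorphic function $Z$ by
$$\lambda e^{Z(w,y)}=\varphi_l(w_l,\eta_\lambda(y)),\qquad|\im Z(0,0)-\im z_*|\le\pi .$$

\begin{lemma}\label{Z}
We have $Z(w,y)=Z(0,0)+O(1)=z_*+O(e^j)$ and $|\partial_yZ(w,0)|\asymp1$.
\end{lemma}

\begin{proof}
Let $F(\tilde w,\tilde y)$ be a logarithm of $\varphi_l(\tilde w,\tilde y)$ on $D(0,1/4)\times D(1/3,1/20)$. The map $\varphi_l(\tilde w,\cdot)$ is univalent on $\DD$ and vanishes at $\tilde w$. Koebe's theorems give $\re F=-s_l(\tilde w)+O(1)$ and $|\partial_{\tilde y}F|\asymp1$.

By (S3) and (S4), $|\re F|\le C\exp(2e^j)$. Hence $|\partial_{\tilde w}F|\le C\exp(2e^j)$ for $|\tilde w|\le1/100$. By (S1) and \eqref{far}, the variation of $w_l$ changes $F$ by $o(1)$. The lemma now follows from the choice of $l$.
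\end{proof}

Let $\zeta(w,y)$ be the logarithm of $Z(w,y)/\lambda$ which is close to $\zeta$. We have $|z_*|\ge\exp(e^j)/2$, and $|\lambda-\lambda'|\le C10^{-\exp(e^j)}$ by (S1) and \eqref{far}. Lemmas~\ref{Z} and~\ref{persist} give
$$|\zeta(w,y)-f_\lambda^{n-1}(x)|\le Ce^j\exp(-e^j)+2e^{j^2/2}|\lambda-\lambda'|\le\delta_j/10 .$$
Therefore $\zeta(w,y)\in D(\zeta,1/100)$ and
\begin{equation}\label{near}
|\theta_\lambda(\zeta(w,y))-x|\le\delta_j/10 .
\end{equation}
The \emph{visiting step to $x$} is
$$\psi_k(w,y)=\beta_{x,\lambda}\big(\theta_\lambda(\zeta(w,y))\big).$$
By the chain rule, (S2) and Lemma~\ref{persist}(2),
\begin{equation}\label{cost}
s_{k+1}-s_k=\log|Z|+O(j^2)\in\big[\tfrac9{10}e^j,\,3e^j\big].
\end{equation}
This is the bound announced in Section~\ref{stages}, so the induction continues.

\subsection{The parameters obtained}
Let $K$ be the last checkpoint and put
$$\mathcal W=\Lambda_K(D(0,1/100)).$$
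This is an open subset of $\mathcal V$ which meets $\Mis$. Consider the quadrant
$$H=\{z:\ \re z\le-2N,\ \im z\le0\}.$$
It contains all the sets $\hat H_j^-$.

\begin{lemma}\label{avoid}
For every checkpoint $k$ and all $(w,y)\in\DD^2$, the orbit of $\varphi_k(w,y)$ under $f_{\Lambda_k(w)}$ avoids $H$ up to time $n_k$.
\end{lemma}

\begin{proof}
We argue by induction on $k$. The first checkpoint and the elementary branches involve only bounded orbits. A visiting step has three other parts. The part given by $\theta_\lambda$ stays in $\{\re z\ge-N-1\}$. The point $Z$ lies in $\hat H_j^+$. The part given by $\varphi_l$ is covered by the induction hypothesis.
\end{proof}

\section{Markov properties of the transitions between levels}\label{markov}

We fix $\lambda\in\mathcal W$ and write $f=f_\lambda$. Let
$$L_j=2\pi\lceil\exp(2e^{j-M})\rceil .$$

\begin{definition}
A \emph{cell of level $j$} is a half-open square of the grid $L_j\mathbb Z^2$ which is contained in $\hat H_j^+\cup\hat H_j^-$. Its \emph{extension} is the concentric disc of radius $10L_j$.
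\end{definition}

The aim of this section is to prove the following.

\begin{proposition}\label{transition}
There is an absolute constant $C_1$ with the following property. Let $j_0\le j\le j_1-M$ with $|W_j^+|>0$, and let $Q$ be a cell of level $j+M$. There are disjoint sets $U\subset Q$ and integers $t(U)\ge1$ such that:
\begin{enumerate}
\item $f^{t(U)}$ maps $U$ bijectively onto a cell of level $j$, and the inverse is the restriction of a branch which maps the extension of this cell into $Q$;
\item $f^i(U)\cap H=\emptyset$ for $1\le i\le t(U)$;
\item the sets $U$ cover a proportion at least $1-3/M^2$ of $Q$;
\item for each Borel set $A$, the points of the sets $U$ which visit $A$ at a time in $[1,t(U)]$ form a proportion of $Q$ at least equal to
$$\frac1{20}-C_1\frac{|\hat W_j\setminus A|}{|W_j^+|}.$$
\end{enumerate}
\end{proposition}

\subsection{Decomposition of a cell}
Write $L=L_{j+M}$. We consider the steps $k$ for which $[s_k,s_{k+1}]$ is contained in the range of $-\re z$ on $Q$. By \eqref{range} and (S4), these are consecutive visiting steps to points of $X_j$. By \eqref{cost}, their number lies between $L/(3e^j)-2$ and $10L/(9e^j)$.

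Let $Q_k$ be the set of $z\in Q$ which are at distance at least $1$ from $\partial Q$ and satisfy
$$s_k+e^j/M^2\le-\re z\le s_{k+1}-e^j/M^2 .$$
Since $L\ge\exp(2e^j)$, these rectangles cover a proportion at least $1-3/M^2$ of $Q$.

Let $x\in X_j$ be the point visited at step $k$, and keep the notation of Section~\ref{visit}. During this step the singular orbit passes through the points
$$x_k=v_{n_k+n_*}\qquad\text{and}\qquad\xi_k=v_{n_k+n_*+n}.$$
By \eqref{near} we have $|x_k-x|\le\delta_j/10$, and $\xi_k\in H_j^+(1/50)$. The branches along the singular orbit from these two points back to $0$ are
\begin{align*}
\Xi_k(u)&=\varphi_k(w_k,\beta_{x,\lambda}(u)),&&u\in D(x,\rho_*),\\
\Theta_k(u)&=\Xi_k(\theta_\lambda(\log(u/\lambda))),&&u\in D(\xi_k,|\xi_k|/2),
\end{align*}
where the logarithm takes its values in $D(\zeta,1)$. We have $\varphi_{k+1}(w_{k+1},y)=\Theta_k(Z(w_k,y))$. So Lemma~\ref{Z} and Koebe's theorem give
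\begin{equation}\label{derivatives}
|\Xi_k'(x_k)|\asymp e^{-s_k},\qquad|\Theta_k'(\xi_k)|\asymp e^{-s_{k+1}} .
\end{equation}

\subsection{Proof of properties (1), (2) and (3)}
Let $z\in Q_k$ and $t=1+n_k+n_*+n$. Since $j\ge M^3$, both $j^2$ and $\log L_j$ are $o(e^j/M^2)$. By \eqref{cost} and \eqref{derivatives}, the number $|f(z)|=|\lambda|e^{\re z}$ is $o(|\xi_k\Theta_k'(\xi_k)|)$. Hence $f(z)$ belongs to the image of $\Theta_k$, and $|f^t(z)-\xi_k|\asymp\exp(s_{k+1}+\re z)$. This gives
$$\exp\Big(\frac{e^j}{2M^2}\Big)\le|f^t(z)-\xi_k|\le|\xi_k|\exp\Big(-\frac{e^j}{2M^2}\Big).$$

Consequently the square $Q'$ of the grid $L_j\mathbb Z^2$ containing $f^t(z)$ is a cell in $\hat H_j^+$. Its extension lies in the domain of $\Theta_k$, and its diameter is $o(1)$ times its distance to $\xi_k$. So the branch $\log(\Theta_k/\lambda)$ along $z,\dots,f^t(z)$ is defined on the extension, and its image has diameter $o(1)$. In particular this image lies in $Q$. We let $U$ be the image of $Q'$ by this branch, and put $t(U)=t$.

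Two sets $U$ with the same $k$ are equal or disjoint. Sets with different $k$ lie in disjoint vertical strips. They cover the rectangles $Q_k$, so (1) and (3) hold. Property (2) follows from Lemma~\ref{avoid} and Lemma~\ref{persist}(3).

\subsection{Proof of property (4)}
Consider the annulus
$$A_k=\{u:\ \delta_j\le|u-x_k|\le\delta_j^{1/2}\}\subset\hat W_j .$$
By \eqref{derivatives}, if $f(z)\in\Xi_k(A_k)$ then
$$s_k+e^j/4-O(1)\le-\re z\le s_k+e^j/2+O(1).$$
Hence each point of $\Xi_k(A_k)$ has $(1+o(1))L/2\pi$ preimages in $Q_k$.

Restrict the normalized area of $Q$ to $Q_k\cap f^{-1}(\Xi_k(A_k))$, and let $\nu_k$ be the image of this measure under $f^{1+n_k+n_*}$. On $A_k$ we have $|\Xi_k'/\Xi_k|(u)=(1+o(1))/|u-x_k|$. So $\nu_k$ is carried by $A_k$, and its density and total mass are
$$\frac{1+o(1)}{2\pi L\,|u-x_k|^2}\qquad\text{and}\qquad(1+o(1))\frac{e^j}{4L}.$$
It follows that $\nu=\sum_k\nu_k$ has mass at least $1/12-o(1)\ge1/20$.

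The points of $X_j$ are visited in cyclic order, and $L$ is much larger than $e^j\#X_j$ by \eqref{net}. So each point of $X_j$ is visited in at most $2L/(e^j\#X_j)$ of our steps. The density of $\nu$ at a point $u$ is therefore at most
$$\frac{1}{e^j\,\#X_j}\sum_{\substack{x\in X_j\\ \delta_j/2\le|u-x|\le2\delta_j^{1/2}}}\frac1{|u-x|^2}.$$
As $X_j$ is $\delta_j$-separated, the sum is at most an absolute multiple of $\delta_j^{-2}\log(1/\delta_j)=\delta_j^{-2}e^j/2$. By \eqref{net}, the density is at most $C_1/|W_j^+|$ with $C_1$ absolute. Since $\nu$ is carried by $\hat W_j$,
$$\nu(A)\ge\frac1{20}-C_1\frac{|\hat W_j\setminus A|}{|W_j^+|}.$$
This proves (4), and completes the proof of Proposition~\ref{transition}.\qed

\section{Proof of Theorem \ref{thmA} and Theorem \ref{thmB}}\label{proofs}

\subsection{Proof of Theorem \ref{thmA}}
The conclusions of Propositions~\ref{tail} and~\ref{summable} are incompatible. So every absolutely continuous invariant probability is invertible. A measure equivalent to Lebesgue measure is not invertible, because $f(z+2\pi i)=f(z)$.

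Suppose now that $f$ is conservative and has an invariant probability with density $h$. Let $X=\{h>0\}$. Up to null sets $f(X)\subset X$, so the points of $f^{-1}(X)\setminus X$ never return to this set. Hence $f^{-1}(X)=X$ up to a null set. Thus $X$ is essentially invariant under translation by $2\pi i$, and the measure is not invertible. This is a contradiction.\qed

\subsection{Proof of Theorem \ref{thmB}}
For $\varepsilon>0$ and $B\ge1$, let $\mathcal F(\varepsilon,B)$ be the set of parameters for which $f_\lambda$ has an invariant measure with a density $h$ such that
$$1/B\le h\le B\quad\text{on a Borel set }A\subset D(3,3)\text{ with }|D(3,3)\setminus A|\le\varepsilon .$$

\begin{proposition}\label{nowhere}
There is an absolute constant $\varepsilon_0>0$ such that, for every $B$, the set $\mathcal F(\varepsilon_0,B)\cap\Bif$ is nowhere dense in $\Bif$.
\end{proposition}

\begin{proof}
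By Lemma~\ref{transversal}, any open set which meets $\Bif$ contains a transversal parameter $\lambda_0$. For large $N$ it also contains the open set $\mathcal W$, which meets $\Bif$. It is enough to show that $\mathcal W\cap\mathcal F(\varepsilon_0,B)=\emptyset$ when $N$ is large. Suppose that $\lambda$ lies in this intersection, and let $\mu$, $h$ and $A$ be the corresponding measure, density and set.

\emph{Step 1. The initial distribution.}
Let $x\in W_j^-$ and $n=n(x)$. By Lemma~\ref{persist}, $f^n(x)$ lies in a cell of level $j$ contained in $\hat H_j^-$, and the branch along $x,\dots,f^n(x)$ is defined on the extension of this cell. Let $G_j\supset W_j^-$ be the union of the resulting pull-backs of cells. By Remark~\ref{disjoint}, any two of these pull-backs are equal or disjoint, and the sets $G_j$ are pairwise disjoint subsets of $D(3,3)$.

Put $a=\sum_ja_j\ge c_0$. Let $\mathbb P$ be the probability which gives mass $a_j/a$ to $G_j$ and is uniform on it. Since $|G_j|\ge a_j$, the density of $\mathbb P$ is at most $1/c_0$.

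\emph{Step 2. Many visits to $A$.}
Starting from a cell of level $j$ with $a_j>0$, we apply Proposition~\ref{transition} $M$ times, going down to the levels $j-M,j-2M,\dots,j-M^2$. This is allowed by \eqref{masses}. We stop following an orbit when it falls outside the sets $U$. Let $V(x)\le M$ be the number of completed transitions during which the orbit of $x$ visits $A$. We put $V=0$ outside these sets $G_j$.

By Proposition~\ref{transition}(1), the branch from the current cell back to the starting point is always defined on the extension of the cell. By Koebe's theorem there is an absolute constant $K_0$ such that, conditionally on the past transitions, the density of the position in the current cell is within a factor $K_0$ of the uniform one. By property (3), each of the $M$ transitions is reached with probability at least $1-3K_0/M\ge1/2$, conditionally on $G_j$.

We now use property (4), the inequality $|W^+_{j-iM}|\ge a_j$ and the disjointness of the sets $\hat W_j$:
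\begin{align*}
\int V\,d\mathbb P&\ge\sum_{i=1}^M\ \sum_{j:\,a_j>0}\frac{a_j}{a}\,\frac1{2K_0}\Big(\frac1{20}-C_1\frac{|\hat W_{j-iM}\setminus A|}{a_j}\Big)\\
&\ge\frac M{2K_0}\Big(\frac1{20}-\frac{C_1\varepsilon_0}{c_0}\Big).
\end{align*}
Moreover $\int_{\C\setminus A}V\,d\mathbb P\le M\varepsilon_0/c_0$. Since $c_0$, $C_1$ and $K_0$ are absolute, we can fix an absolute $\varepsilon_0$ such that $\int_AV\,d\mathbb P\ge M/(100K_0)$. As $h\ge1/B$ on $A$, we get
\begin{equation}\label{many}
\int V\,d\mu\ge\frac{c_0M}{100K_0B}.
\end{equation}

\emph{Step 3. Few visits to $A$.}
A point of $G_j$ enters $H$ at a time $1\le n\le N$. By Proposition~\ref{transition}(2), it does not return to $H$ during the transitions. With the notation of Lemma~\ref{kac}, this gives $V\le\sum_{n=1}^N(\mathbf 1_H\,\mathcal N)\circ f^n$. By invariance and Lemma~\ref{kac},
$$\int V\,d\mu\le N\mu(A)\le9\pi BN .$$
Since $M=N^2$, this contradicts \eqref{many} for large $N$.
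\end{proof}

By Proposition~\ref{nowhere} and Proposition~\ref{ergodic} below, there is a dense $G_\delta$ subset of $\Bif$ which avoids $\mathcal F(\varepsilon_0,B)$ for all integers $B\geq1$, and on which $f_\lambda$ is conservative and ergodic. Let $\lambda$ belong to it, and suppose that $\mu$ is a non-zero absolutely continuous $\sigma$-finite invariant measure.

The density $h$ of $\mu$ is finite almost everywhere. If $\{h=0\}$ had positive area, its preimages would cover almost all of $\C$. They all have zero $\mu$-measure, so $\mu$ would vanish. Hence $0<h<\infty$ almost everywhere, and $\lambda\in\mathcal F(\varepsilon_0,B)$ for large $B$. This contradiction proves Theorem~\ref{thmB}.\qed

\appendix

\section{Generic ergodicity}\label{appendix}

Ergodic exponential maps with a dense singular orbit were first constructed by Wang and Zhang \cite{WZ}. We need the following generic statement.

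\begin{proposition}\label{ergodic}
There is a dense $G_\delta$ subset of $\Bif$ on which $f_\lambda$ is conservative and ergodic.
\end{proposition}

\begin{proof}
Let $D$ be a disc with rational centre and radius such that $0\notin4D$, and let $k\ge1$. Let $\mathcal G(D,k)$ be the set of parameters for which there are finitely many branches $\varphi_i$, each defined near $\overline{2D}$, such that the sets $\varphi_i(\overline D)$ are disjoint, lie in $D(0,k)$, and leave uncovered an area less than $1/k$ of this disc. Branches persist on compact sets under perturbation, so $\mathcal G(D,k)$ is open.

We claim that it contains $\Mis$. Let $\lambda\in\Mis$, with singular orbit $P$. Almost every $x$ is not a preimage of a point of $P$, and almost no orbit tends to infinity \cite{EL}. Since the cycle in $P$ is repelling, almost every orbit has an accumulation point $z\in\C\setminus P$. Fix such $x$ and $z$, and a disc $D(z,2\rho)$ disjoint from $P$.

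A branch of order one on $3D$ with large imaginary part has its image disjoint from $P$, so it can be continued along any backward orbit. By the blow-up property there are such continuations, of arbitrarily large order, which send the centre of $D$ into $D(z,\rho/2)$. The corresponding images of $\overline{2D}$ have diameter tending to $0$. Otherwise, by Koebe's theorem, infinitely many iterates of a fixed disc would lie in $3D$. So some branch maps $\overline{2D}$ into $D(z,\rho)$.

For the same reason, the pull-backs of $D(z,\rho)$ along the orbit of $x$ shrink to $x$, and they have bounded distortion. Hence there are arbitrarily small sets $\varphi(\overline D)$ whose area is at least $c(x)$ times the squared diameter of $\varphi(\overline D)\cup\{x\}$. Vitali's covering theorem now proves the claim.

Let $\lambda$ belong to all the sets $\mathcal G(D,k)$. Let $|A|>0$ and let $Z$ be the set of points which never visit $A$. For each $\varepsilon>0$, Lebesgue's density theorem gives one of our discs with $|D\setminus A|\le\varepsilon|D|$. By Koebe's theorem,
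$$|Z\cap D(0,k)|\le1/k+C\varepsilon k^2$$
with $C$ absolute. Letting $\varepsilon\to0$ and then $k\to\infty$ gives $|Z|=0$. The preimages of $Z$ are also null, so almost every point visits $A$ infinitely often.
\end{proof}

\end{document}
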